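# Dimension-free gradient Hölder estimates for the infinite heat equation and the infinity Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that viscosity solutions of the infinite heat equation $u_t=\Delta_\infty u$, and of its normalized version, have a Hölder continuous spatial gradient in every dimension. The exponent and the constant are absolute, and bounded source terms are allowed. The main step is a dimension-free $C^{1,\alpha}$ estimate for $|\Delta_\infty u|\le M$, which is new even for infinity-harmonic functions. The proof uses no blow-up argument. As an application, the convergence to the friendly giant proved by Laurençot and Stinner holds locally in $C^1$.

## 1. Introduction

Write $X[\xi]=\langle X\xi,\xi\rangle$ and $\Delta_\infty u=D^2u[Du]$. We consider
$$u_t=|Du|^{\gamma-2}\Delta_\infty u+f,\qquad 0\le\gamma\le2 .$$
The case $\gamma=2$ is the infinite heat equation, and $\gamma=0$ is the normalized equation.

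### Previous results

For $f=0$, well-posedness and large-time behaviour were studied in [1, 2, 11, 18]. For the infinite heat equation with zero boundary values, Laurençot and Stinner [14] proved that nonnegative solutions satisfy $t^{1/2}u\to f_\infty$ uniformly, where $f_\infty$ is the "friendly giant". For the normalized equation, the known interior regularity is Lipschitz continuity in space and $1/2$-Hölder continuity in time; see [11] and [15, Remark 1.4]. To our knowledge, even everywhere differentiability in space was open for both equations when $n\ge2$.

For $\Delta_\infty u=0$ in the plane, Savin [19] proved $C^1$ regularity, Evans and Savin [8] proved $C^{1,\alpha}$, and Xu [21] recently proved $C^{1,1/3}$; see also [20]. In higher dimensions, Evans and Smart [9] proved everywhere differentiability. Lindgren [16] extended this to $\Delta_\infty u=f$ with $f\in C^1$.

The best previous result for $n\ge3$ is OpenAI's preprint [17] of October 2026. It gives a $C^{1,\alpha_n}$ estimate for $\Delta_\infty u=0$. Its exponent and constant come from compactness arguments and depend on $n$.

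### New results

All differential inequalities are understood in the viscosity sense, for continuous functions. *Absolute* means independent of all data, **including the dimension**. Put $Z_r=B_r\times(-r,r)$.

**Theorem A.** *There are absolute constants $\alpha>0$ and $C$ with the following property. Let $n\ge1$ and $\gamma\in[0,2]$, and suppose*
$$|u|\le1,\qquad \bigl|u_t-|Du|^{\gamma-2}\Delta_\infty u\bigr|\le1\qquad\text{in }Z_1 .$$
*Then $u$ is differentiable in $x$ throughout $Z_{1/2}$, and there*
$$|Du|\le C,\qquad |Du(x,t)-Du(y,s)|\le C\bigl(|x-y|+|t-s|^{1/2}\bigr)^\alpha .$$

**Theorem B.** *There are absolute constants $\alpha_0>0$ and $C$ such that every bounded solution of $|\Delta_\infty u|\le M$ in $B_1\subset\mathbb R^n$ satisfies*
$$\|Du\|_{C^{0,\alpha_0}(B_{1/2})}\le C\bigl(\operatorname{osc}_{B_1}u+M^{1/3}\bigr).$$

**Corollary C.** *Let $\Omega$ be a bounded domain satisfying a uniform exterior sphere condition. Let $u$ solve $u_t=\Delta_\infty u$ with zero boundary values and initial datum $0\le u_0\in C_0(\overline\Omega)$, $u_0\not\equiv0$. Then $Du$ is locally Hölder continuous in $\Omega\times(0,\infty)$, also across the free boundary. Moreover $f_\infty\in C^{1,\alpha}_{\rm loc}(\Omega)$, and $t^{1/2}u(\cdot,t)\to f_\infty$ in $C^{1,\alpha'}_{\rm loc}(\Omega)$ for every $\alpha'<\alpha$.*

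Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ [5] shows that the exponents cannot exceed $1/3$. We do not reach this value. Our exponents are computable in principle but very small.

### Method

We take two ideas from [17]. One is to measure flatness by sheared affine fits, which are related to the scaling in [8]. The other is to use the Jensen defect of a variance-penalized envelope that preserves subsolutions. The convexity of Hopf–Lax flows comes from [3, 12], and the slope estimates from [6].

The main new ingredient is Lemma 5, a convexity inequality for a Lasry–Lions envelope [13] with two *different* parameters. As in the comparison proof of Armstrong and Smart [4], the difference of the parameters brings in the local slope. The lemma shows that an almost maximal defect persists down $N$ dyadic scales with a bounded loss in the squared slope. Lemma 7 shows that such a defect forces a loss proportional to $N$. Together they replace the blow-up and Liouville arguments of [17]. The parabolic theorem then follows from a Hölder estimate in time with exponent greater than $1/2$.

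## 2. Preliminaries

In Sections 2 and 3, $u:\mathbb R^n\to\mathbb R$ is $L$-Lipschitz. It satisfies $|\Delta_\infty u|\le M$ in an open set containing all the points, optimizers and segments used. Thus $\Delta_\infty\phi\ge-M$ for test functions touching from above, and $\Delta_\infty\phi\le M$ for those touching from below.

**Lemma 1.** *Let $\Delta_\infty u_i\ge-M$ and $\mu_i>0$. Suppose $\sum_{i=1}^k\mu_iu_i(y_i)-\Phi(y_1,\dots,y_k,t)$ has a local maximum, where $\Phi$ is smooth and $t\in\mathbb R$. Put $p_i=D_{y_i}\Phi/\mu_i$. At the maximum, for any choice of signs,*
$$D^2\Phi[(\pm p_1,\dots,\pm p_k,1)]\ge-M\sum\mu_i .$$

*Proof.* Apply the theorem on sums [7, Theorem 3.2] to the functions $\mu_iu_i$ and the zero function of $t$. For each $\varepsilon>0$ it gives $(p_i,X_i)\in\overline J^{2,+}u_i(y_i)$ and $a\ge0$ with
$$\operatorname{diag}(\mu_1X_1,\dots,\mu_kX_k,a)\le D^2\Phi+\varepsilon(D^2\Phi)^2 .$$
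Evaluate on the stated vector, use $X_i[p_i]\ge-M$, and let $\varepsilon\to0$. ∎

### Hopf–Lax operators

Define
$$T^su(x)=\max_y\Bigl(u(y)-\frac{|y-x|^2}{2s}\Bigr),\qquad T_su=-T^s(-u),\qquad T^0u=T_0u=u .$$
Both families are semigroups, and optimizers lie within distance $2Ls$ of $x$. Put
$$H^+(x,s)=\frac{T^su(x)-u(x)}s,\qquad H^-(x,s)=\frac{u(x)-T_su(x)}s .$$

**Lemma 2.**

1. *The function $s\mapsto T^su(x)+Ms^2/2$ is convex. Both functions $H^\pm(x,s)+Ms/2$ are nondecreasing in $s$.*
2. *As $s\downarrow0$, the functions $H^\pm(x,s)$ have a common limit $H(x)$.*
3. *For all $s>0$, $\ u(y)-u(x)\le \frac{|y-x|^2}{2s}+s\sup_{[x,y]}H$.*

*Proof.* (1) Suppose $\phi(s)$ touches $T^su(x)$ from above. Then $u(y)-|y-x|^2/(2s)-\phi(s)$ has a local maximum in $(y,s)$. The quadratic term is affine along the direction $((y-x)/s,1)$, so Lemma 1 gives $\phi''\ge-M$. This proves convexity. Monotonicity follows by applying it to $\pm u$.

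(2) Let $x_s$ be a maximizer for $T^su(x)$. For $s<\sigma$,
$$H^+(x,s)\le H^-(x_s,s)\le H^-(x_s,\sigma)+M\sigma/2 .$$
Let $s\to0$ and then $\sigma\to0$. The reverse inequality follows by considering $-u$.

(3) Put $p=(y-x)/s$. The Lipschitz function $\tau\mapsto u(x+\tau p)-\tau|p|^2/2$ has derivative at most $H(x+\tau p)$ almost everywhere. Integrate over $[0,s]$. ∎

### The defect

Let $\Gamma_su=T_sT^su$. This is the infimum of the paraboloids $a+|\cdot-w|^2/(2s)$ lying above $u$. Equivalently, $\Gamma_su-|\cdot|^2/(2s)$ is the concave envelope of $u-|\cdot|^2/(2s)$. Hence
$$\Gamma_su(x)=\max\Bigl\{\sum\mu_i\Bigl(u(x_i)-\frac{|x_i-x|^2}{2s}\Bigr):\ \sum\mu_ix_i=x\Bigr\},\tag{2.1}$$
where the maximum is over finite convex combinations. It is attained by points within distance $4Ls$ of $x$, namely contact points of an optimal paraboloid.

The *defect* is $\delta_s=\Gamma_su-u\ge0$. By (2.1) it is nondecreasing in $s$. We write $\delta^-_s$ for the defect of $-u$.

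If $\delta_s(x)\le a$ and $\delta_s^-(x)\le a$, then there is a vector $p$ with
$$|u(x+\xi)-u(x)-p\cdot\xi|\le3a+2|\xi|^2/s\qquad\text{for all }\xi .\tag{2.2}$$
Indeed, put $e=a+|\xi|^2/(2s)$. The optimal paraboloids for $\pm u$ give vectors $p,p'$ with $p'\cdot\xi-e\le u(x+\xi)-u(x)\le p\cdot\xi+e$. Using this for $\pm\xi$ gives $|(p-p')\cdot\xi|\le2e$, and (2.2) follows.

### Fits and scaling

A pair $(q,c)\in\mathbb R^n\times\mathbb R$ is a *$\lambda$-fit at $(x,s)$* if its *frame function*
$$v(\xi,t)=u(x+tq+\xi)-u(x)-q\cdot\xi-t\bigl(c+\tfrac12|q|^2\bigr)$$
satisfies
$$|v(\xi,t)|\le\lambda s+\frac{|\xi|^2}{4s}\qquad(|t|\le s,\ \xi\in\mathbb R^n).\tag{2.3}$$
Here $t$ is only an auxiliary parameter. The pair $(-q,c)$ is then a $\lambda$-fit for $-u$, with frame function $-v(\xi,-t)$. Expanding the square gives
$$T^\sigma u(x+tq+\xi)=u(x)+q\cdot\xi+\tfrac t2|q|^2+(t+\sigma)c+\max_{\xi'}\Bigl(v(\xi',t+\sigma)-\frac{|\xi'-\xi|^2}{2\sigma}\Bigr).\tag{2.4}$$

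For $\tau,E>0$, consider the rescaling
$$\tilde u(x)=\frac{u(x_0+\tau\sqrt E\,x)}{\tau E}.\tag{2.5}$$
It divides scales $s$ by $\tau$, and divides $\delta_s/s$, $\delta^-_s/s$ and $\lambda$ by $E$. It replaces $L$ by $L/\sqrt E$ and $M$ by $M\tau/E$.

## 3. Decay of the defect

Given $\Lambda\ge1$, call $(x,s)$ *$E$-good* if $\delta_s(x)\le Es$, $\delta^-_s(x)\le Es$, and there is a $\Lambda E$-fit at $(x,s)$.

**Proposition 3.** *There are absolute constants $\Lambda\ge1$, $S\ge4$ and $\eta\in(0,\frac12]$ with the following property. Let $u$ be $L$-Lipschitz with $L\ge1$, and let $|\Delta_\infty u|\le M\le1/S$ in $B_{SL}$. If every $(x,s)\in B_{SL}\times(0,S]$ is $1$-good, then $(0,1)$ is $(1-\eta)$-good.*

The constant $S$ is chosen last. By (2.3) with $t=0$, a $\Lambda$-fit satisfies $|q|\le L+\Lambda+1$. Once the other parameters of the proof are fixed, every point used therefore lies in $B_{C'L}$ and every scale is at most $C'$, with $C'$ absolute. So we may use the hypotheses freely and take $M$ as small as needed.

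### 3.1. Improving the fit

We first choose $\Lambda$ so that there is a $\Lambda/2$-fit at $(0,1)$. After rescaling with $E=\Lambda$ and $\tau=1$, both defects are at most $s/\Lambda$ and $1$-fits exist. We need a $\frac12$-fit at $(0,1)$.

Let $\ell\ge2$ be large, and let $v$ be the frame function of a $1$-fit $(q,c)$ at $(0,\ell)$. In this subsection $C$ is independent of $\ell$ and $\Lambda$. The symbol $o(1)$ denotes an error that tends to zero as $\Lambda\to\infty$ and $M\to0$, at a rate depending only on $\ell$.

Apply (2.2) at the points $tq$ with $s=\sqrt\Lambda$. For $|t|\le\ell$ this gives
$$|v(\xi,t)-a(t)-b(t)\cdot\xi|\le3\Lambda^{-1/2}(1+|\xi|^2),\qquad a(t)=v(0,t).$$
We have $|a|\le\ell$. Testing with $\pm\xi$, $|\xi|=\ell$, gives $|b|\le2$ for large $\Lambda$. Hence, for $|\xi|\le\ell^2$ and $-1\le t\le\ell$,
$$P(\xi,t):=\max_{\xi'}\Bigl(v(\xi',t)-\frac{|\xi'-\xi|^2}{2(t+2)}\Bigr)=a(t)+b(t)\cdot\xi+\frac{t+2}2|b(t)|^2+o(1).$$
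By (2.4) and Lemma 2, $P(\xi,t)+Mt^2/2$ is convex in $t$.

For $|t|\le1$, write $t=-(1-\mu)+\mu\ell$, so that $0\le\mu\le2/\ell$. Convexity gives
$$\bigl(b(t)-(1-\mu)b(-1)-\mu b(\ell)\bigr)\cdot\xi\le C\ell+o(1)\qquad(|\xi|\le\ell^2).$$
Therefore $|b(t)-b(0)|\le C/\ell+o(1)$ on $[-1,1]$.

Now take $\xi=0$. Convexity shows that $a$ lies below its chord on $[-1,1]$, up to an error $C/\ell+o(1)$. The same argument for $-u$ shows that it lies above the chord, up to the same error. Since $a(0)=0$, there is $c_1\in\mathbb R$ with
$$|v(\xi,t)-c_1t-b(0)\cdot\xi|\le\bigl(C/\ell+o(1)\bigr)(1+|\xi|^2)\qquad(|t|\le1,\ \xi\in\mathbb R^n).$$
Substitute $\xi=tb(0)+\xi'$, and fix first $\ell$ and then $\Lambda$ large. This gives a $\frac12$-fit at $(0,1)$ with slope $q+b(0)$.

We now undo this rescaling. From here on $\Lambda$ is fixed and $C$ denotes absolute constants. By the symmetry $u\mapsto-u$, it remains to prove $\delta_1(0)\le1-\eta$.

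### 3.2. Geometry of the fits

Choose a $\Lambda$-fit $(q(x,s),c(x,s))$ at each $(x,s)$. Define the convex sets
$$Q_R(x,s)=\{x+tq(x,s)+\xi:\ |t|\le Rs,\ |\xi|\le Rs\}.$$

**Lemma 4.**

1. *We have $|H^\pm(x,s)-c(x,s)|\le C$. Optimizers for $T^su(x)$ and $T_su(x)$ lie within $Cs$ of $x+sq(x,s)$ and $x-sq(x,s)$, respectively.*
2. *If $R\ge2$, $y\in Q_R(x,s)$ and $1/R\le s'/s\le R$, then*
$$|q(y,s')-q(x,s)|+|c(y,s')-c(x,s)|\le C\log R .$$
3. *If $0<t\le\sigma$ and $w$ is a minimizer for $T_t(T^\sigma u)(x)$, then $|w-x+tq(x,\sigma)|^2\le Ct\sigma$.*

*Proof.* (1) This is immediate from (2.3) and (2.4), applied to $\pm u$.

(2) Denote the two fits by $(q,c)$ and $(q',c')$. Suppose first that $y\in Q_{1/2}(x,s)$ and $s/2\le s'\le s$. For $|\xi|\le s$,
$$u(y+\xi)-u(y)=q\cdot\xi+O(s)=q'\cdot\xi+O(s),$$
so $|q-q'|\le C$. Evaluating $u(y+sq'/2)-u(y)$ with both fits gives $c'-c=-\frac12|q-q'|^2+O(1)=O(1)$.

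Iterating this with $y=x$ shows that the fits at $(x,s)$ and $(x,\sigma)$ differ by at most $C(1+|\log(\sigma/s)|)$. In the general case take $\sigma=C_1R^2s$, with $C_1$ a large absolute constant. The last bound gives $y\in Q_{1/2}(x,\sigma)$. Now compare the fits at $(x,s)$, $(x,\sigma)$, $(y,\sigma)$ and $(y,s')$ in turn.

(3) Use the fit at $(x,\sigma)$ and write $w=x-tq+\xi$. By (2.4), $\xi$ minimizes
$$\frac{|\xi|^2}{2t}+\max_{\xi'}\Bigl(v(\xi',\sigma-t)-\frac{|\xi'-\xi|^2}{2\sigma}\Bigr).$$
At $\xi=0$ this is at most $\Lambda\sigma$. Taking $\xi'=\xi$ shows that it is always at least $|\xi|^2/(4t)-\Lambda\sigma$. ∎

Part (2) gives two inclusion rules for $R\ge2$. If $y\in Q_R(x,s)$ and $R'=CR\log R$, then
$$Q_R(x,s)\subset Q_{R'}(y,s),\qquad Q_R(y,s)\subset Q_{R'}(x,s).\tag{3.1}$$
If $\sigma\ge s$, then
$$Q_R(x,s)\subset Q_{R''}(x,\sigma),\qquad R''=CR\,\frac s\sigma\log\frac{2\sigma}s .\tag{3.2}$$

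### 3.3. The convexity inequality

**Lemma 5.** *Let $0<h\le1$ and $M\le h$. Let $\theta=0$ or $h\le\theta\le\frac12$. Put $D_0=0$ and, for $\theta>0$,*
$$D_\theta(z)=\delta_\theta(z)-h\bigl(c(z,1)-c(z,\theta)\bigr).$$
*For each $x$ there are $z,z'\in Q_{C/h}(x,1)$ such that*
$$\delta_1(x)\le\frac1{2-\theta}D_\theta(z)+\frac{1-\theta}{2-\theta}\,\delta_2(z')+Ch .$$
*The constant $C$ is independent of $h$ and $\theta$.*

*Proof.* For $0\le t\le2$ set
$$W_t=T_tT^{t+h}u=\Gamma_t(T^hu).$$

*Step 1: a formula for $W_t$.* We claim that
$$W_t(z)=\max\Bigl\{\sum\mu_iu(y_i)-\frac{|m-z|^2}{2h}-\frac{\sum\mu_i|y_i-m|^2}{2(t+h)}\Bigr\},\qquad m=\sum\mu_iy_i,\tag{3.3}$$
where the maximum is over all finite convex combinations. For $t=0$ this is the definition of $T^hu$. For $t>0$, formula (2.1) shows that $W_t(z)$ is the maximum of
$$\sum\mu_i\Bigl(u(y_i)-\frac{|y_i-x_i|^2}{2h}-\frac{|x_i-z|^2}{2t}\Bigr)\qquad\text{subject to }\sum\mu_ix_i=z .$$
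For fixed $y_i$ the optimal choice is $x_i=z+\frac t{t+h}(y_i-m)$, which gives (3.3).

*Step 2: comparison with $\Gamma_tu$.* We claim that
$$W_t(z)\le\Gamma_tu(z)+h\bigl(c(z,\sigma)+C\bigr)\qquad(t+h\le\sigma\le3),\tag{3.4}$$
$$W_1(z)\ge\Gamma_1u(z)+h\bigl(c(z,1)-C\bigr).\tag{3.5}$$

For (3.4), let $w$ be a minimizer for $T_t(T^tu)(z)$, with $w=z$ if $t=0$. By Lemma 4(3) and (3.2), $w\in Q_C(z,\sigma)$. By Lemma 2(1), the slope of $s\mapsto T^su(w)$ on $[t,t+h]$ is at most its slope on $[\sigma,2\sigma]$ plus $CM$. Hence
$$W_t(z)-\Gamma_tu(z)\le T^{t+h}u(w)-T^tu(w)\le h\bigl(2H^+(w,2\sigma)-H^+(w,\sigma)+CM\bigr).$$
Now apply Lemma 4(1) and (2).

For (3.5), let $w\in Q_C(z,1)$ be a minimizer for $T_1(T^{1+h}u)(z)$. Then
$$W_1(z)-\Gamma_1u(z)\ge T^{1+h}u(w)-T^1u(w)\ge h\bigl(H^+(w,1)-M\bigr),$$
and Lemma 4 applies again.

*Step 3: localization.* Let $(q,c)$ be the chosen fit at $(x,3)$. Write $\langle\xi\rangle=\sqrt{1+|\xi|^2}$ and $z=x+(t-1)q+\xi$, and set
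$$F(\xi,t)=W_t(z)-u(z)-hc-h\langle\xi\rangle .$$
By (3.4) with $\sigma=3$ and Lemma 4(2),
$$F(\xi,t)\le\delta_t(z)+Ch\log(2+|\xi|)-h\langle\xi\rangle\le\delta_t(z)+Ch-\tfrac h2|\xi|.\tag{3.6}$$
Also $W_t(z)\ge T^hu(z)\ge u(z+hq)-h|q|^2/2$, so the fit gives $F(0,t)\ge-C$. Since $\delta_t\le2$, there is an absolute $C_2$ such that
$$g(t)=\max_{|\xi|\le C_2/h}F(\xi,t)$$
is attained only at interior points. The function $g$ is continuous on $[0,2]$.

*Step 4: $g$ is almost convex.* Suppose a smooth function $\phi$ touches $g$ from above at $t\in(0,2)$. Take a maximizing $\xi$ and an optimal combination in (3.3), and freeze its weights $\mu_i>0$. Then $\sum\mu_iu(y_i)-u(z)-\Phi$ has a local maximum in $((y_i),z,t)$, where
$$\Phi=\frac{|m-z|^2}{2h}+\frac{\sum\mu_i|y_i-m|^2}{2(t+h)}+h\langle z-x-(t-1)q\rangle+\phi(t).$$
Put $p=(m-z)/h$ and $e=\xi/\langle\xi\rangle$. Apply Lemma 1,1-homogeneously weighted as above, with the velocities
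$$\dot y_i=\frac{D_{y_i}\Phi}{\mu_i}=p+\frac{y_i-m}{t+h},\qquad\dot z=-D_z\Phi=p-he,\qquad\dot t=1 .$$
Along this straight motion $\dot m=p$, so $m-z$ has velocity $he$. Each $y_i-m$ stays proportional to $t+h$, so the second term of $\Phi$ is affine. We obtain
$$-2M\le h|e|^2+h\,\frac{|p-he-q|^2}{\langle\xi\rangle}+\phi''(t).\tag{3.7}$$

To estimate $p$, let $w$ be a minimizer for $T_t(T^{t+h}u)(z)$. At $z$, the function $W_t$ is touched from above by a paraboloid with gradient $(z-w)/t$. By (3.3), it is touched from below by a paraboloid with gradient $p$. Thus $p=(z-w)/t$, and Lemma 4(3) and (2) give
$$|p-q|\le|p-q(z,t+h)|+|q(z,t+h)-q|\le Ct^{-1/2}+C\log(2+|\xi|+3/t).$$
Hence $|p-he-q|^2\le C\langle\xi\rangle/t$, and (3.7) yields $\phi''(t)\ge-Ch/t$. It follows that $g(t)+Ch\,t\log t$ is convex on $[0,2]$. Since $t\log t$ is bounded there,
$$g(1)\le\frac1{2-\theta}g(\theta)+\frac{1-\theta}{2-\theta}g(2)+Ch .$$

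*Step 5: conclusion.* By (3.5), $g(1)\ge\delta_1(x)-Ch$. By (3.6), $g(0)\le Ch$, and $g(2)\le\delta_2(z')+Ch$ at a maximizing point $z'$. For $\theta\ge h$, use (3.4) with $\sigma=2\theta$, together with
$$c(z,2\theta)\le c(z,\theta)+C,\qquad c(z,1)-c\le C\log(2+|\xi|)\le\langle\xi\rangle+C .$$
These give $g(\theta)\le D_\theta(z)+Ch$ at a maximizing point $z$. ∎

### 3.4. A defect forces the slope to increase

**Lemma 6.** *For each $R\ge2$ there are $\ell\ge2R$ and $\kappa>0$, depending only on $R$, with the following property. Suppose $M\ell\le\kappa$, $0<s\le1$, $y\in Q_R(z,s)$ and $\delta_s(y)\ge s/4$. Then*
$$\sup_{Q_{\ell^2}(z,s)}H\ge H(z)+\kappa .$$

*Proof.* By scaling, assume $s=1$. Put $Q=Q_{\ell^2}(z,1)$ and $\bar H=\sup_QH$, and suppose $\bar H<H(z)+\kappa$.

Let $z^\pm=z\pm\ell p^\pm$ be optimizers for $T^\ell u(z)$ and $T_\ell u(z)$. Lemma 4 gives $|p^\pm-q(z,1)|\le C\log\ell$. By Lemma 2, $H^\pm(z,\ell)\ge\bar H-2\kappa$, so
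$$u(z^+)-u(z^-)\ge\frac{|z^+-z^-|^2}{4\ell}+\frac\ell4|p^+-p^-|^2+2\ell\bar H-4\kappa\ell .\tag{3.8}$$

Write $y=z+tq(z,1)+\xi$ with $|t|,|\xi|\le R$. By Lemma 4, the points $y$ and $z^\pm$, and every maximizer for $T^{\ell+t}u(z^-)$, lie in $Q_{C\ell\log\ell}(z,1)$. For large $\ell$ they lie in the convex set $Q$, so Lemma 2(3) applies between any two of them with the bound $\bar H$.

Applied between $z^-$ and $z^+$ with parameter $2\ell$, Lemma 2(3) and (3.8) give $|p^+-p^-|^2\le16\kappa$. Lemma 2(3) also gives
$$T^{\ell+t}u(z^-)\le u(z^-)+(\ell+t)\bar H,\qquad u(y)\ge u(z^+)-\frac{|z^+-y|^2}{2(\ell-t)}-(\ell-t)\bar H .$$
Using $z^-$ as a competitor in $\Gamma_{\ell+t}u(y)=T_{\ell+t}(T^{\ell+t}u)(y)$, we find
$$\delta_1(y)\le\delta_{\ell+t}(y)\le\frac{|y-z^-|^2}{2(\ell+t)}+\frac{|z^+-y|^2}{2(\ell-t)}+2\ell\bar H-u(z^+)+u(z^-).$$
The two quadratic terms add up to
$$\frac{|z^+-z^-|^2}{4\ell}+\frac{\ell\,|y-z_t|^2}{\ell^2-t^2},\qquad z_t=z+\tfrac\ell2(p^+-p^-)+\tfrac t2(p^++p^-).$$
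Moreover $|y-z_t|\le2\ell\sqrt\kappa+CR\log\ell$. With (3.8) we conclude that
$$\delta_1(y)\le C\kappa\ell+CR^2(\log\ell)^2/\ell .$$
Choosing first $\ell$ large and then $\kappa$ small makes this less than $1/4$, a contradiction. ∎

**Lemma 7.** *There is an absolute $c_0>0$ such that the following holds for each integer $N\ge1$, provided $S$ is large in terms of $N$. If $\theta=2^{-N}$ and $\delta_\theta(z)\ge\theta/2$, then*
$$c(z,1)-c(z,\theta)\ge c_0N-C .$$

*Proof.* Put $s_j=2^j\theta$. We first show that, for an absolute $R_0$ and every $0\le J\le N$,
$$\text{some }y\in Q_{R_0}(z,s_J)\text{ satisfies }\delta_{s_J}(y)\ge s_J/4 .\tag{3.9}$$

Set $x_0=z$, and $h_j=h_*2^{-(J-j)/2}$ for $0\le j<J$. Apply Lemma 5 with lower parameter $0$, rescaled to the scale $s_j$. It gives $x_{j+1}\in Q_{C/h_j}(x_j,s_j)$ with
$$\frac{\delta_{s_{j+1}}(x_{j+1})}{s_{j+1}}\ge\frac{\delta_{s_j}(x_j)}{s_j}-Ch_j .$$
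Fix an absolute $h_*$ so small that the losses sum to at most $1/4$. Then $\delta_{s_J}(x_J)\ge s_J/4$.

To locate $x_J$, let $q_j=q(x_j,s_j)$ and $k=J-j$. Lemma 4(2) gives $|q_{j+1}-q_j|\le Ck$, and hence $|q_j-q_J|\le Ck^2$. Consequently
$$x_{j+1}-x_j=t_jq_J+\xi_j,\qquad |t_j|+|\xi_j|\le Ck^22^{-k/2}s_J .$$
Summing gives $z\in Q_C(x_J,s_J)$. By (3.1), this proves (3.9) with $y=x_J$.

Now put $\bar H(s)=\sup_{Q_1(z,s)}H$, and let $z'\in Q_1(z,s_J)$. By (3.1), the point $y$ in (3.9) lies in $Q_R(z',s_J)$ for an absolute $R$. Lemma 6 therefore applies at $z'$, with absolute $\ell$ and $\kappa$. By (3.1) and (3.2), there is an absolute integer $K$ with $Q_{\ell^2}(z',s_J)\subset Q_1(z,2^Ks_J)$. Taking the supremum over $z'$ gives
$$\bar H(2^Ks_J)\ge\bar H(s_J)+\kappa .\tag{3.10}$$

Finally, $|\bar H(s)-c(z,s)|\le C$. The upper bound follows from $H\le H^+(\cdot,s)+Ms/2$ and Lemma 4. The lower bound follows from Lemma 2(3) on the segment $[z,z+sq(z,s)]$ and (2.3). Iterating (3.10) $\lfloor N/K\rfloor$ times and using Lemma 4(2) proves the lemma with $c_0=\kappa/K$. ∎

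### 3.5. End of the proof of Proposition 3

Take $\theta=2^{-N}$ and $h=\theta^2$ in Lemma 5, with $x=0$. Let $z,z'$ be the resulting points.

If $\delta_\theta(z)\ge\theta/2$, then Lemma 7 and $\delta_\theta\le\theta$ give
$$D_\theta(z)\le\theta-h(c_0N-C).$$
Otherwise, Lemma 4(2) gives $D_\theta(z)\le\theta/2+CN\theta^2$, which implies the same bound for large $N$.

Since $\delta_2(z')\le2$, Lemma 5 yields
$$\delta_1(0)\le\frac{\theta+2(1-\theta)}{2-\theta}-h\Bigl(\frac{c_0N}2-C\Bigr)=1-h\Bigl(\frac{c_0N}2-C\Bigr).$$
The constants $c_0$ and $C$ do not depend on $N$. Fix $N$ so large that $c_0N/2-C\ge1$, set $\eta=4^{-N}$, and then choose $S$. ∎

## 4. Proof of Theorem B

If $\Delta_\infty u\ge-M$ near $\overline B_r(x)$, then
$$u(y)-u(x)\le C\Bigl(\frac{\operatorname{osc}_{B_r(x)}u}r+(Mr)^{1/3}\Bigr)|y-x|\qquad(y\in B_r(x)).\tag{4.1}$$
To see this, compare $u$ in the punctured ball with $u(x)+K(\rho-\rho^2/(4r))$, where $\rho=|y-x|$. The infinity Laplacian of this function is at most $-K^3/(8r)$.

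After dividing $u$ by $C(\operatorname{osc}u+M^{1/3})$, we may thus assume that $u$ is $1$-Lipschitz and $|\Delta_\infty u|\le1$ in $B_{0.9}$. Extend it from this ball to a $1$-Lipschitz function on $\mathbb R^n$. Every $(x,s)$ is then $1$-good: both defects are at most $s/2$, and $(q,c)=(0,0)$ is a $1$-fit.

Set
$$E_k=(1-\eta)^k,\qquad s_k=S^{-k}/8,\qquad r_0=0.9,\qquad r_{k+1}=r_k-s_k .$$
Then $r_k>0.7$ for all $k$. We claim that every pair in $B_{r_k}\times(0,s_k]$ is $E_k$-good.

Assume this for $k$, and take $x_0\in B_{r_{k+1}}$ and $0<\tau\le s_{k+1}$. Rescale by (2.5) with $E=E_k$. The new Lipschitz constant is $L=E_k^{-1/2}\ge1$, and the new bound on $|\Delta_\infty\tilde u|$ is $\tau/E_k\le1/S$. The ball $B_{SL}$ corresponds to $B_{S\tau}(x_0)\subset B_{r_k}$, and scales up to $S$ correspond to scales up to $S\tau\le s_k$. Proposition 3 shows that $(x_0,\tau)$ is $E_{k+1}$-good, which proves the claim.

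Define $\beta>0$ by $S^{-\beta}=1-\eta$. Then $\delta_s,\delta_s^-\le Cs^{1+\beta}$ in $B_{0.7}$. Taking $s=r^{2/(2+\beta)}$ in (2.2) gives
$$\inf_p\ \sup_{|\xi|\le r}|u(x+\xi)-u(x)-p\cdot\xi|\le Cr^{1+\alpha_0},\qquad\alpha_0=\frac\beta{2+\beta}.$$

The usual dyadic comparison of these affine approximations proves Theorem B. It is dimension-free, because it only uses that an affine function bounded by $\varepsilon$ on a ball of radius $r$ has slope at most $\varepsilon/r$. ∎

## 5. Proof of Theorem A

For $p\ne0$ put $\Sigma(p)=\{|p|^{\gamma/2-1}p\}$. Let $\Sigma(0)=\{0\}$ if $\gamma>0$, and let $\Sigma(0)$ be the unit sphere if $\gamma=0$. The differential inequality in Theorem A has its standard meaning: whenever $\phi$ touches $u$ or $-u$ from above,
$$\phi_t\le D^2\phi[\xi]+1\qquad\text{for some }\xi\in\Sigma(D\phi).$$
This passes to closed jets because $\Sigma$ has a closed graph.

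The first lemma uses the Ishii–Lions method [10].

**Lemma 8.** *In $Z_{0.9}$, the function $u$ is Lipschitz in $x$ with an absolute constant $L_0$.*

*Proof.* Choose $\zeta\in C_c^\infty(Z_{0.95})$ with $0\le\zeta\le1$ and $\zeta=1$ on $Z_{0.9}$. Taking it radial in $x$, its first and second derivatives are bounded in operator norm by absolute constants. Put
$$r=|x-y|,\qquad P=K/\zeta(x,t),\qquad\rho=Pr,\qquad\Phi=\omega(\rho)=3(1-e^{-\rho}).$$
It suffices to prove $u(x,t)-u(y,t)\le\Phi$ for $\zeta(x,t)>0$ and $|y|\le0.99$, when $K$ is a large absolute constant.

Suppose the difference has a positive supremum. Wherever it is positive, $\rho\le\log3$ and $r\le2/K$. By uniform continuity, $r$ is bounded below along a maximizing sequence, and hence so is $\zeta$. The supremum is therefore attained at an interior point with $x\ne y$.

At that point $1\le\omega'=-\omega''\le3$. With $e=(x-y)/r$,
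$$-D_y\Phi=\omega'Pe,\qquad D_x\Phi=\omega'P(e-\rho D\zeta/K).$$
Put $a=(\omega'P)^{\gamma/2}\ge1$. The vectors $\xi'\in\Sigma(-D_y\Phi)$ and $\xi\in\Sigma(D_x\Phi)$ satisfy $\xi'=ae$ and $\xi=a(e+O(\rho/K))$. The parabolic theorem on sums [7, Theorem 8.3] gives
$$\Phi_t\le D^2_{x,y}\Phi[(\xi,-\xi')]+2 .$$

Along the velocity $(\xi,-\xi')$ we have
$$\dot r=a\bigl(2+O(1/K)\bigr),\quad\ddot r=O(a^2P/K^2),\quad\dot P=O(aP^2/K),\quad\ddot P=O(a^2P^3/K^2).$$
Thus $\dot\rho=aP(2+O(1/K))$ and $\ddot\rho=O(a^2P^2/K)$. For large $K$, the second derivative of $\Phi$ is $\omega'(\ddot\rho-\dot\rho^2)\le-P^2$. Since $\Phi_t=O(P/K)$ and $P\ge K$, this is a contradiction. ∎

**Lemma 9.** *For all $M$ larger than an absolute constant,*
$$|u(x,t)-u(x,s)|\le M|t-s|+CM^{-5/3}\qquad\text{in }Z_{0.7}.$$
*In particular, $|u(x,t)-u(x,s)|\le C|t-s|^{5/8}$ there.*

*Proof.* Let $e(r)$ be the supremum of $|u(x,t)-u(x,s)|-M|t-s|$ over $(x,t),(x,s)\in Z_r$. We prove the following implication for $r\in\{0.9,0.8\}$ and a large absolute $C_0$:
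$$e(r)\le2a\ \text{ and }\ C_0/M\le a\le1\quad\Longrightarrow\quad e(r-0.1)\le Ca^{2/3}/M .\tag{5.1}$$
Applying it first with $a=1$, and then with $a$ a large absolute multiple of $1/M$, gives the first assertion. The second follows by taking $M=|t-s|^{-3/8}$ for small $|t-s|$.

To prove (5.1), fix $(x_0,t_0),(x_0,s_0)\in Z_{r-0.1}$ with $t_0>s_0$. After possibly replacing $u$ by $-u$, it suffices to bound $u(x_0,t_0)-u(x_0,s_0)-M(t_0-s_0)$ when this quantity is positive.

Put $\varepsilon=C_1a^{2/3}/M$. We choose first $C_1$ and then $C_0$ large, so that $\varepsilon/a\le C_1/C_0$ is small. Over $(x,t),(y,s)\in\overline Z_r$ with $t\ge s$, maximize
$$u(x,t)-u(y,s)-M(t-s)-\frac{|x-y|^4}{4\varepsilon^3}-\psi,$$
where
$$\psi=10^4a\bigl(|x-x_0|^2+(t-t_0)^2+(s-s_0)^2\bigr).$$
Comparison with $y=x$ and Lemma 8 give $|x-y|\le C\varepsilon$ at the maximum. Positivity of the maximum gives $\psi\le2a+C\varepsilon\le3a$. So both points lie in the open cylinder $Z_r$. If $t=s$, the maximum is at most $C\varepsilon$, as required.

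Suppose instead that $t>s$. Put $p=|x-y|^2(x-y)/\varepsilon^3$, so that $|p|\le C$. The Hessian of $z\mapsto|z|^4/(4\varepsilon^3)$ at $x-y$ has norm at most $3|p|^{2/3}/\varepsilon$. The theorem on sums, in the variables $(x,t)$ and $(y,s)$, gives matrices $X,Y$ and vectors $\xi\in\Sigma(p+D_x\psi)$, $\xi'\in\Sigma(p)$ such that
$$X[\xi]\ge M-C,\qquad Y[\xi']\le M+C,$$
and, for $0\le\nu\le1$,
$$X[\xi]-(1-\nu)^2Y[\xi']\le\frac{3|p|^{2/3}}\varepsilon\,|\xi-(1-\nu)\xi'|^2+C .$$

Choose $\nu=a/(a+|p|)$. We have $|\xi|,|\xi'|\le C$, and also $|\xi-\xi'|\le C\nu$. The last bound is immediate if $|p|\le Ca$. Otherwise it follows from $|D_x\psi|\le Ca$, since the derivative of $|p|^{\gamma/2-1}p$ is $O(1/|p|)$ on bounded sets. Consequently
$$\nu M\le C|p|^{2/3}\nu^2/\varepsilon+C .$$
Since $|p|^{2/3}\nu\le a^{2/3}$ and $\nu\ge a/C$, we obtain
$$M\le Ca^{2/3}/\varepsilon+C/a\le CM/C_1+CM/C_0 .$$
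This is impossible for large $C_1$ and $C_0$. ∎

**Completion of the proof.** Fix $(x_0,t_0)\in Z_{0.6}$ and a large $M$. Let $a=CM^{-5/3}$ be the error term in Lemma 9, and put $\chi(t)=\sqrt{M^2(t-t_0)^2+a^2}$. On $B_{0.7}$ define
$$u^+(x)=\max_{|t|\le0.7}\bigl(u(x,t)-\chi(t)\bigr),\qquad u^-(x)=\min_{|t|\le0.7}\bigl(u(x,t)+\chi(t)\bigr).$$
These functions are $L_0$-Lipschitz, and $|u^\pm-u(\cdot,t_0)|\le a$ by Lemma 9. For large $M$ the optimizing times are interior.

If $\phi$ touches $u^+$ from above, then $\phi+\chi$ touches $u$ from above. Since $|\chi'|\le M$ and $|D\phi|\le L_0$ at the contact point, we get $\Delta_\infty u^+\ge-M'$ with $M'=CM$. Similarly, $\Delta_\infty u^-\le M'$.

Let $w$ be the supremum of all continuous $v$ on $B_{0.7}$ satisfying
$$\Delta_\infty v\ge-M',\qquad u^+-2a\le v\le u^- .$$
This family contains $u^+-2a$ and is locally equi-Lipschitz by (4.1). So $w$ is continuous and $\Delta_\infty w\ge-M'$.

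We also have $\Delta_\infty w\le M'$. Indeed, suppose $\phi$ touches $w$ from below at $x$ with $\Delta_\infty\phi(x)>M'$. Then $w(x)<u^-(x)$, since otherwise $\phi$ would touch $u^-$ from below. Replacing $w$ near $x$ by $\max(w,\phi+\varepsilon-|\cdot-x|^4)$, with $\varepsilon>0$ small, produces a larger member of the family. This is a contradiction.

We have thus found $w$ with
$$|\Delta_\infty w|\le CM,\qquad|w-u(\cdot,t_0)|\le CM^{-5/3}.$$
On $B_1$, the function $Mw(x_0+x/M)$ has oscillation and infinity Laplacian bounded by absolute constants. By Theorem B, for $r\le1/(2M)$, the function $w$ is within $Cr(Mr)^{\alpha_0}$ of an affine function $l$ on $B_r(x_0)$.

For small $r$, choose $M=r^{-4/5}$. Using Lemma 9 once more,
$$\sup_{B_r(x_0)\times(t_0-r^2,\,t_0+r^2)}|u(x,t)-l(x)|\le C\bigl(r^{1+\alpha_0/5}+r^{4/3}+r^{5/4}\bigr)\le Cr^{1+\alpha},$$
where $\alpha=\alpha_0/5$. Comparing these approximations at dyadic scales and on overlapping cylinders proves Theorem A. ∎

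## 6. Proof of Corollary C

By [14, Theorem 1.2 and Corollary 1.3], there is $f_\infty\in C_0(\overline\Omega)$ such that $0\le u\le t^{-1/2}f_\infty$ and $t^{1/2}u(\cdot,t)\to f_\infty$ uniformly.

The infinite heat equation is invariant under
$$u\mapsto A^{-1}u(x_0+rx,\ t_0+r^4A^{-2}t).$$
So Theorem A applies near every point of $\Omega\times(0,\infty)$, which gives the first assertion.

The solutions $u_\lambda(x,t)=\lambda^{1/2}u(x,\lambda t)$ are uniformly bounded on $\Omega\times[\frac12,2]$. By Theorem A, the functions $u_\lambda(\cdot,1)$ are bounded in $C^{1,\alpha}$ on each compact subset of $\Omega$. They converge uniformly to $f_\infty$ as $\lambda\to\infty$. Hence $f_\infty\in C^{1,\alpha}_{\rm loc}(\Omega)$, and interpolation gives convergence in $C^{1,\alpha'}_{\rm loc}(\Omega)$ for every $\alpha'<\alpha$. ∎

## References

1. G. Akagi, P. Juutinen, R. Kajikiya, *Asymptotic behavior of viscosity solutions for a degenerate parabolic equation associated with the infinity-Laplacian*, Math. Ann. 343 (2009).
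2. G. Akagi, K. Suzuki, *Existence and uniqueness of viscosity solutions for a degenerate parabolic equation associated with the infinity-Laplacian*, Calc. Var. PDE 31 (2008).
3. S. Armstrong, M. Crandall, V. Julin, C. Smart, *Convexity criteria and uniqueness of absolutely minimizing functions*, Arch. Ration. Mech. Anal. 200 (2011).
4. S. Armstrong, C. Smart, *An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions*, Calc. Var. PDE 37 (2010).
5. G. Aronsson, *On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$*, Manuscripta Math. 47 (1984).
6. M. Crandall, L. C. Evans, R. Gariepy, *Optimal Lipschitz extensions and the infinity Laplacian*, Calc. Var. PDE 13 (2001).
7. M. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).
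8. L. C. Evans, O. Savin, *$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions*, Calc. Var. PDE 32 (2008).
9. L. C. Evans, C. Smart, *Everywhere differentiability of infinity harmonic functions*, Calc. Var. PDE 42 (2011).
10. H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).
11. P. Juutinen, B. Kawohl, *On the evolution governed by the infinity Laplacian*, Math. Ann. 335 (2006).
12. P. Juutinen, E. Saksman, *Hamilton–Jacobi flows and characterization of solutions of Aronsson equations*, Ann. Sc. Norm. Super. Pisa (2007).
13. J.-M. Lasry, P.-L. Lions, *A remark on regularization in Hilbert spaces*, Israel J. Math. 55 (1986).
14. Ph. Laurençot, C. Stinner, *Refined asymptotics for the infinite heat equation with homogeneous Dirichlet boundary conditions*, arXiv:1004.4418.
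15. S.-C. Lee, H. Yun, *Time derivative estimates for normalized parabolic $p$-Laplace equations*, arXiv:2609.15501.
16. E. Lindgren, *On the regularity of solutions of the inhomogeneous infinity Laplace equation*, Proc. Amer. Math. Soc. 142 (2014).
17. OpenAI, *Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions*, preprint, 4 October 2026, github.com/openai/math.
18. M. Portilheiro, J. L. Vázquez, *Degenerate homogeneous parabolic equations associated with the infinity-Laplacian*, arXiv:1009.3166.
19. O. Savin, *$C^1$ regularity for infinity harmonic functions in two dimensions*, Arch. Ration. Mech. Anal. 176 (2005).
20. A. Sobral, E. Teixeira, J. M. Urbano, *Qualitative-to-quantitative regularity for degenerate equations*, arXiv:2610.13137.
21. K. Xu, *Infinity-harmonic functions and inverse mean curvature flow clusters*, arXiv:2607.06698.
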